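# Instability of radial bound states of the nonlinear Schrödinger equation in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the sign-changing radial standing waves of
$$i\partial_t\Psi+\Delta\Psi+|\Psi|^{p-1}\Psi=0\quad\text{in }\mathbb R\times\mathbb R^n,\qquad 1<p<\tfrac{n+2}{n-2}.$$
Their instability is classical for $p>1+4/n$. It is also expected in the mass-subcritical range, where the ground state is stable. For $n\ge7$ we prove that every such wave is linearly and orbitally unstable, for every exponent and every number of nodes. The unstable eigenvalue is real and its eigenfunction is a dipole. For $n=4,5,6$ we prove instability for all but finitely many nodal numbers, uniformly in $p$, and for all nodal numbers when $p$ is close to $1$.

## 1. Introduction and main results

For $1<p<(n+2)/(n-2)$, consider
$$i\partial_t\Psi+\Delta\Psi+|\Psi|^{p-1}\Psi=0\quad\text{in }\mathbb R\times\mathbb R^n.\tag{1.1}$$
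After scaling, its standing waves have the form $e^{it}u(x)$, where
$$-\Delta u+u-|u|^{p-1}u=0,\qquad u\in H^1(\mathbb R^n)\setminus\{0\}.\tag{1.2}$$
A radial solution is real up to a constant phase. The positive one, $Q$, is the *ground state*. A real radial solution that changes sign is a *bound state*.

Linearizing (1.1) at $e^{it}u$ gives the eigenvalue problem
$$L_-w_2=\lambda w_1,\qquad L_+w_1=-\lambda w_2,\tag{1.3}$$
where $L_-=-\Delta+1-|u|^{p-1}$ and $L_+=-\Delta+1-p|u|^{p-1}$. The wave is *linearly unstable* if (1.3) has an eigenvalue with positive real part. It is *orbitally stable* if solutions starting sufficiently close to $u$ in $H^1$ are global and stay as close as prescribed to $\{e^{i\vartheta}u(\cdot+y)\}$. Otherwise it is *orbitally unstable*.

The radial solutions of (1.2) are now classified. Berestycki and Lions [2] constructed infinitely many and conjectured that there is one for each nodal number. Kwong [9] proved uniqueness of the ground state. Tang [13] proved the conjecture for $n\ge3$. Zhang and Zhang [16] treated the plane and the sublinear equation, and Liu, Sun and Zou [10] treated the logarithmic equation. The next question is which of these states can persist under the flow.

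For $Q$ the answer is known: it is orbitally stable exactly when $p<1+4/n$ [1, 4, 15]. For bound states, the basic results are due to Jones [8] and Grillakis [7], who obtained real unstable eigenvalues from a mismatch between the Morse indices of $L_+$ and $L_-$. In particular, every bound state is linearly unstable when $p>1+4/n$ [7]. Georgiev and Ohta [6] proved that linear instability of any solution of (1.2) implies orbital instability, in every dimension and for every exponent in our range.

For $p<1+4/n$, the index count in the radial class gives no instability. Excited states are nevertheless expected to be unstable; see [5, Section 4]. This is not automatic at the linear level. Planar vortices of large degree are unstable [11], but the computations in [5] suggest that some vortices are spectrally stable for $p$ near $1$.

Our main theorem settles the question for bound states in all dimensions $n\ge7$.

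**Theorem 1.1.** *Let $n\ge7$ and $1<p<(n+2)/(n-2)$, and let $u$ be any bound state of (1.2). Then (1.3) has a real eigenvalue $\lambda>0$ with eigenfunctions of the form*
$$\big(h_1(|x|),h_2(|x|)\big)\,x_j/|x|,\qquad j=1,\dots,n.$$
*The standing wave $e^{it}u$ is orbitally unstable.*

Together with the results on $Q$, this gives a complete classification.

**Corollary 1.2.** *Let $n\ge7$ and $1<p<(n+2)/(n-2)$. A radial standing wave of (1.1) is orbitally stable if and only if $p<1+4/n$ and its profile is the ground state, up to phase and scaling.*

A different argument gives the following in dimensions four to six.

**Theorem 1.3.** *Let $n\in\{4,5,6\}$ and $1<p<(n+2)/(n-2)$. There are absolute constants $p_*>1$ and $k_*$ such that a bound state with $k$ zeros is linearly and orbitally unstable whenever $p<p_*$ or $k\ge k_*$.*

Thus, for $n\ge4$, only finitely many pairs $(n,k)$ remain undecided. They have $n\le6$, and the undecided exponents lie in $[p_*,1+4/n]$. We do not settle these cases, and we do not treat $n=2,3$.

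The proof of Theorem 1.1 takes place in the sector of first spherical harmonics. Translation invariance shows that $L_+$ has exactly $k$ negative eigenvalues there. We prove that $L_-$ has at most $k-1$ nonpositive ones. We borrow from [13, 16] the decomposition into phases between consecutive critical points of $u$, and the strategy of carrying a sign from one phase to the next. The quantities involved are different, and there are three main ingredients.

- A generalized Pohozaev function $K$, of the kind used in [12], almost solves the equation satisfied by a Wronskian $\sigma$ attached to $L_-$. This gives a quantity $I$ whose derivative has the sign of $-(|u|)'$ as long as $\sigma>0$.
- While $|u|$ decreases, a barrier built from the energy gives a lower bound for the growth of $I$.
- An integral estimate shows that this growth exceeds the loss incurred while $u$ passes through a zero and reaches its next critical point.

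Section 2 contains the basic identities and the index reduction. Section 3 constructs the barrier, and Section 4 proves the phase transition lemma. Theorem 1.1 is proved in Section 5 and Theorem 1.3 in Section 6. The index criterion is proved in the Appendix.

## 2. Basic properties of radial solutions

Put $\varepsilon=p-1$ and $m=n-1$, and define
$$V(s)=|s|^\varepsilon-1,\qquad b(s)=\frac{\varepsilon}{p+1}|s|^\varepsilon,\qquad 2F(s)=s^2\big(V(s)-b(s)\big).$$
Then $F'(s)=sV(s)$. Let $\alpha_*$ be the positive zero of $F$. A bound state satisfies
$$u''+\frac mr u'+V(u)u=0,\qquad u'(0)=0,$$
and we may assume $u(0)>0$. We write $V$ and $b$ for $V(u(r))$ and $b(u(r))$, so $b'$ denotes a derivative in $r$. Set
$$E=u'^2+2F(u),\qquad \omega=-\frac{ru'}u .$$
Then $E'=-2mu'^2/r$. We use the following facts from [13, Propositions 2.2, 2.4 and 2.5].

**Proposition 2.1.** *Let $n\ge3$ and let $u$ be a bound state.*

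(i) *It has finitely many zeros $z_1,\dots,z_k$, all simple. Its critical points satisfy*
$$0=c_0<z_1<c_1<\dots<z_k<c_k,\qquad |u(c_0)|>\dots>|u(c_k)|>\alpha_*.$$

(ii) *It decays exponentially, and $u'/u\to-1$ as $r\to\infty$.*

(iii) *For all $r>0$, one has $E>0$ and $rE+(m-1)uu'>0$.*

### 2.1. Reduction to a Wronskian

Let $X_1$ and $X_2$ be the spaces of real $L^2$ functions of the forms $h(|x|)x_1/|x|$ and $h(|x|)x_1x_2/|x|^2$, respectively. Both reduce $L_\pm$, whose essential spectrum is $[1,\infty)$. The next statement is a version of the criterion of Jones and Grillakis [7, 8].

**Proposition 2.2.** *Let $X=X_1$ or $X_2$. Suppose that, on $X$, the number of negative eigenvalues of $L_+$ exceeds the number of nonpositive eigenvalues of $L_-$. Then (1.3) has an eigenvalue $\lambda>0$ with eigenfunction in $X\times X$.*

Let $\phi$ be the solution of
$$\phi''+\frac mr\phi'-\frac m{r^2}\phi+V\phi=0,\qquad \phi(r)\sim r\quad(r\to0).$$
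This is the equation $L_-w=0$ in $X_1$. Define
$$\sigma=r^m(u\phi'-u'\phi),\qquad\text{so that}\qquad \sigma'=mr^{m-2}u\phi.\tag{2.1}$$
Note that $\sigma>0$ for small $r>0$.

**Lemma 2.3.** *If $\sigma$ has a positive zero, then the hypothesis of Proposition 2.2 holds on $X_1$.*

*Proof.* The function $\partial_1u\in X_1$ lies in the kernel of $L_+$, and $u'$ has $k$ positive zeros. By Sturm's oscillation theorem, $L_+$ has exactly $k$ negative eigenvalues on $X_1$.

For $h=u,\phi$, define Prüfer angles by $\cot\vartheta_h=r^mh'/h$ and $\vartheta_h(0)=\pi/2$. Sturm comparison gives $\vartheta_u>\vartheta_\phi$ for $r>0$. Also, $\sigma$ is a positive multiple of $\sin(\vartheta_u-\vartheta_\phi)$. Hence $\vartheta_u-\vartheta_\phi=\pi$ at the first positive zero $r_0$ of $\sigma$.

Continue $\phi$ beyond $r_0$ by the multiple of $u$ with the same Cauchy data at $r_0$. The resulting function decays, has $k-1$ zeros, and defines an element of the kernel of
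$$\widetilde L=L_--mr^{-2}\mathbf 1_{\{r>r_0\}}\quad\text{on }X_1 .$$
So $\widetilde L$ has exactly $k-1$ negative eigenvalues.

A nonzero finite combination of eigenfunctions of $L_-$ cannot vanish for all $r>r_0$. Therefore $\widetilde L$ is negative definite on the nonpositive spectral subspace of $L_-$ in $X_1$. That subspace has dimension at most $k-1$. ∎

### 2.2. Auxiliary functions

Define
$$K=r^mE+mr^{m-1}uu'.$$
Direct differentiation gives
$$K'=-mr^{m-2}u(u'+rbu),\qquad (rK)'=r^m(E-mbu^2).\tag{2.2}$$
Where $u\ne0$, we also have
$$\Big(-\frac{u'}u\Big)'=\frac K{r^mu^2}+b,\qquad r\omega'=\frac K{r^{m-2}u^2}+\omega+r^2b.\tag{2.3}$$

Our main auxiliary function is
$$I=\frac{\sigma K'-K\sigma'}{mr^{m-2}u^2}=\sigma\Big(-\frac{u'}u-rb\Big)-K\frac\phi u.\tag{2.4}$$
Expanding the last expression gives
$$I=-r^m\big[u'\phi'+(V-b)u\phi\big]-mr^{m-1}u'\phi-rb\sigma .$$
Thus $I$ is locally absolutely continuous, also across the zeros of $u$, and $I(0)=0$. Differentiate (2.4), using (2.1)–(2.3) and $(\phi/u)'=\sigma/(r^mu^2)$. All terms but one cancel:
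$$I'=-r\sigma\,b'.\tag{2.5}$$

Where $\sigma>0$, put $\eta=r\sigma'/\sigma$. If also $u\neq0$, then
$$r\eta'=m-\eta^2-(2\omega-m+1)\eta,\qquad \frac{rI}{\sigma}=\omega-r^2b-\frac\eta m\,\frac K{r^{m-2}u^2}.\tag{2.6}$$

Finally, define the *amplitude* $A(r)>\alpha_*$ by $2F(A)=E$. Then $A\ge|u|$, with equality at the critical points. Put
$$\xi=\frac{|u|}A,\qquad \theta=1-\frac{b(A)}{V(A)}=\frac E{A^2V(A)}\in(0,1),\qquad \psi(\xi)=\frac{1-\xi^\varepsilon}\varepsilon .$$
Since $2F(\xi A)=\xi^2\big(E-2A^2b(A)\psi(\xi)\big)$, we obtain
$$\frac{u'^2}{A^2V(A)}=g_\theta(\xi):=\theta(1-\xi^2)+2(1-\theta)\xi^2\psi(\xi),\qquad \frac{rA'}A=-m\,g_\theta(\xi).\tag{2.7}$$

In Sections 3–5 we assume $n\ge7$. Thus $m\ge6$ and $0<\varepsilon<4/5$, and
$$1-\xi\le\psi(\xi)\le\log(1/\xi)\qquad(0<\xi\le1).\tag{2.8}$$

## 3. Analysis before a zero

In this section we fix $i\in\{1,\dots,k\}$ and assume
$$\sigma>0\ \text{ on }(0,\infty),\qquad I(c_{i-1})\ge0.\tag{3.1}$$
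Since $|u|$ decreases on $(c_{i-1},z_i)$, equation (2.5) gives $I>0$ on $(c_{i-1},z_i]$.

**Lemma 3.1.** *Assume (3.1), and put $q=u'^2/E$. On $(c_{i-1},z_i)$,*
$$\omega>(m-1)q,\qquad \frac{1+\eta}m\le\frac16+\frac9{9+10q}.\tag{3.2}$$

*Proof.* The first inequality is Proposition 2.1(iii), since $uu'=-ru'^2/\omega$ and $\omega>0$.

Fix $0<\alpha<2/(n+2)$. We claim that
$$\eta(1+\alpha\omega)<m\quad\text{on }(c_{i-1},z_i).\tag{3.3}$$
Where $\eta>0$, write $\Omega=m/\eta=\omega+r\phi'/\phi$.

We first check (3.3) near the left endpoint. If $i\ge2$, then $\omega=0$ and $K>0$ at $c_{i-1}$, so (2.6) gives $\eta(c_{i-1})<0$. If $i=1$, put $V_0=V(u(0))>0$. As $r\to0$,
$$\omega=\frac{V_0}nr^2+o(r^2),\qquad \frac{r\phi'}\phi=1-\frac{V_0}{n+2}r^2+o(r^2).$$
Hence $\Omega=1+\frac2{n+2}\omega+o(\omega)$, and (3.3) holds near $0$.

Suppose that (3.3) fails at a first point. There $\Omega=1+\alpha\omega>1$. By (2.6),
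$$r\Omega'=2\omega\Omega-(\Omega-1)(\Omega+m).$$
Since $I\ge0$, (2.6) also gives $K/(r^{m-2}u^2)\le\Omega(\omega-r^2b)$. By (2.3), it follows that $r\omega'\le\omega(\Omega+1)$. Therefore
$$r(\Omega-\alpha\omega)'\ge\omega\big[2(1-\alpha)\Omega-\alpha n\big]>0.$$
This is impossible at a first point of failure, which proves (3.3).

Let $\alpha\uparrow2/(m+3)$ and use $\omega>(m-1)q$. Since $2(m-1)/(m+3)\ge10/9$ and $1/m\le1/6$, we obtain (3.2). ∎

Our barrier is
$$\Phi=b\big(\min\{A,\kappa|u|\}\big),\qquad \kappa=\sqrt{10/3}.$$
Note that $0.6<\log\kappa<0.61$.

**Lemma 3.2.** *Assume (3.1). Then $I\ge r\sigma(\Phi-b)$ on $(c_{i-1},z_i)$.*

*Proof.* We have $\Phi\ge b$, with equality at $c_{i-1}$. By (2.5),
$$\big[I-r\sigma(\Phi-b)\big]'=-\sigma\big[(1+\eta)(\Phi-b)+r\Phi'\big]\quad\text{a.e.}$$
It is therefore enough to prove
$$(1+\eta)(\Phi-b)\le-r\Phi'.\tag{3.4}$$
Write $y=\xi^2$, $g=g_\theta(\xi)$ and $\psi=\psi(\xi)$. Then $q=g/\theta\ge1-y$.

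**Case 1: $y<0.3$.** Here $\Phi=b(\kappa|u|)$, so
$$\Phi-b\le0.61\,\varepsilon\Phi,\qquad -r\Phi'=\varepsilon\Phi\,\omega.$$
Since $q\ge0.7$, (3.2) gives $1+\eta\le0.73m$ and $\omega\ge0.7(m-1)\ge0.58m$. This proves (3.4).

**Case 2: $y\ge0.3$.** Here $\Phi=b(A)$. By (2.7), inequality (3.4) becomes
$$\frac{1+\eta}m\le\frac g\psi=\theta\,\frac{1-y}\psi+2(1-\theta)y.\tag{3.5}$$
By (2.8), we have $(1-y)/\psi\ge2(1-y)/\log(1/y)\ge2y$. So the right side of (3.5) is at least $2y$. By (3.2), the left side is at most
$$S(y)=\frac16+\frac9{19-10y}.$$
The function $S$ is convex, and $S(y)\le2y$ at $y=0.4$ and at $y=1$. Thus (3.5) holds for $y\ge0.4$.

Now let $0.3\le y\le0.4$. Then
$$S(y)<0.77,\qquad \frac{1-y}\psi\ge1.16,\qquad 2y\psi\ge2y(1-\sqrt y)\ge0.27.$$
If $\theta\ge0.31$, then $g/\psi\ge1.16\,\theta+0.6(1-\theta)>0.77$, and (3.5) follows. If $\theta\le0.31$, then
$$q=1-y+\frac{1-\theta}\theta\,2y\psi\ge1.2 .$$
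In this case (3.2) gives $(1+\eta)/m\le\frac16+\frac37<0.6\le g/\psi$. ∎

## 4. Transition to the next phase

Fix $i\in\{1,\dots,k\}$ and write $z=z_i$, $c=c_i$. Let $a\in(c_{i-1},z)$ be the point where $|u(a)|=|u(c)|$. The following estimate concerns $u$ alone.

**Lemma 4.1.** *One has $K>0$ on $[a,c]$, and*
$$\int_a^c rK\,b'\,dr<aK(a)\big(\Phi(a)-b(u(a))\big).\tag{4.1}$$

### 4.1. Normalization and a bound on the radius

From now until the end of the proof of Lemma 4.1, $\theta$ denotes the constant $\theta(c)$, and $g=g_\theta$. Divide $u$ by $|u(c)|$ and multiply the variable $r$ by $\sqrt{V(u(c))}$. This divides $V$ and $b$ by $V(u(c))$. It preserves the identities of Section 2 and multiplies both sides of (4.1) by the same positive number.

In the new variables $|u(a)|=|u(c)|=1$, and
$$b(\lambda)=(1-\theta)\lambda^\varepsilon,\qquad 2F(\lambda)=\theta-g(\lambda)\le\theta\lambda^2\qquad(0\le\lambda\le1).$$
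Put $D(r)=E(r)-\theta$. On $[a,c]$,
$$u'^2=D+g(|u|),\qquad D'=-\frac{2m}ru'^2,\qquad D(c)=0.$$
Define the constants
$$d=D(a),\qquad \gamma=1.85\,\theta+0.42(1-\theta),\qquad \Xi=\sqrt{d+\gamma}.$$
By (2.8), $g\le\theta+(1-\theta)/e\le\gamma$. Hence $|u'|\le\Xi$ on $[a,c]$.

Let $\ell(r)=\int_r^c|u'|$, which decreases from $2$ to $0$ on $[a,c]$.

**Lemma 4.2.** *On $[a,c]$ one has $r|u'|\ge(m-1)\ell$. Moreover, $ad\ge2(m-1)\Xi$.*

*Proof.* Use $\ell$ as the independent variable, and denote its derivative by a dot. Put
$$G=\int_0^\ell\sqrt{g(|u|)}\,d\ell,\qquad T=\sqrt{\ell^2D+3G^2},\qquad Y=rD.$$
We claim that $Y>(m-1)T$ for $\ell>0$. First,
$$\dot Y=2m|u'|-\frac D{|u'|}\ge(2m-1)|u'|.\tag{4.2}$$
In particular $Y\ge(2m-1)G$. As $\ell\to0$, $G$ has exact order $\ell^{3/2}$ and $D=O(\ell^{3/2})$. So the claim holds for small $\ell$.

Suppose that $Y=(m-1)T$ at a first positive $\ell$. Put $t=\ell^2D/T^2<1$. We have
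$$T\dot T=\ell D+3G\sqrt g+\frac{m\ell^2|u'|}r .$$
The Cauchy–Schwarz inequality gives
$$\ell D+3G\sqrt g\le|u'|\,T\sqrt{3-2t}\le|u'|\,T(2-t).$$
At the point in question, $m\ell^2|u'|/r=\frac m{m-1}\,t\,|u'|\,T$. Consequently
$$(m-1)\dot T\le(2m-2+t)|u'|<\dot Y,$$
a contradiction. This proves the claim.

It follows that $r|u'|\ge r\sqrt D\ge(m-1)\ell$. Next, Minkowski's inequality and (2.8) give
$$3\Big(\int_0^1\sqrt{g(\lambda)}\,d\lambda\Big)^2\ge3\Big(\frac{\pi^2}{16}\theta+\frac{32}{225}(1-\theta)\Big)\ge\gamma .$$
Thus $T(a)\ge2\Xi$, which proves the second assertion. ∎

### 4.2. Proof of Lemma 4.1

**Step 1. Positivity of $K$.** On $[z,c]$ we have $uu'\ge0$, so $K>0$. Let $a\le r<z<\bar r\le c$ satisfy $|u(r)|=|u(\bar r)|=\lambda$. By (2.2) and integration by parts,
$$K(r)-K(\bar r)=m\int_r^{\bar r}\Big[\frac{m-2}2t^{m-3}(\lambda^2-u^2)+t^{m-1}bu^2\Big]dt>0.$$
So $K>0$ on $[a,c]$.

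**Step 2. Reformulation.** Since $b(1)-b=\varepsilon(1-\theta)\psi(|u|)$, integration by parts and (2.2) show that the left side of (4.1) equals $\varepsilon(1-\theta)J$, where
$$J=\int_a^c\psi(|u|)\,r^m\big(E-mbu^2\big)\,dr .$$
Put $L=(A(a)^\varepsilon-1)/\varepsilon>0$. Then
$$\Phi(a)-b(1)\ge\varepsilon(1-\theta)\min\{L,0.6\}.$$
It suffices to prove
$$J<aK(a)\min\{L,0.6\}.\tag{4.3}$$

**Step 3. An upper bound for $J$.** Let $a_*\in(a,z)$ and $c_*\in(z,c)$ be the points where $F(u)=0$, and let $\lambda_*$ be the value of $|u|$ there. The function $H=r^m\sqrt E$ satisfies
$$(H^2)'=4mr^{2m-1}F(u).$$
Hence $H\le H_*:=H(a_*)$ on $[a,c_*]$. On $[c_*,c]$, the function $r^m|u'|$ decreases from $H(c_*)\le H_*$.

Since $2F(u)\le\theta u^2\le Eu^2$, we have $u'^2\ge E(1-u^2)$. Therefore
$$\frac{r^mE}{|u'|}\le\frac{H_*}{\sqrt{1-u^2}}\ \text{ on }(a,z),\qquad \frac{r^mE}{|u'|}\le\frac{H_*}{1-u^2}\ \text{ on }(z,c).$$
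We use the integrals
$$\int_0^1\psi\,d\lambda=\frac1{1+\varepsilon},\qquad \int_0^1\frac{\log(1/\lambda)}{\sqrt{1-\lambda^2}}d\lambda=\frac\pi2\log2,\qquad \int_0^1\frac{\log(1/\lambda)}{1-\lambda^2}d\lambda=\frac{\pi^2}8.$$
Subtract $1$ from each of the two kernels and apply (2.8) to the remainders. Since $\frac\pi2\log2+\frac{\pi^2}8-2<0.33$, we get
$$\int_a^c\psi\,r^mE\,dr\le C_\varepsilon H_*,\qquad C_\varepsilon:=\frac2{1+\varepsilon}+0.33\le2.33.\tag{4.4}$$

We next estimate $H_*$. On $[a,z]$, write $\lambda=|u|$, so that $\ell=1+\lambda$. Integrating the first inequality of Lemma 4.2 gives $(r/a)^{m-1}\le2/(1+\lambda)$. Hence
$$(r/a)^{2m}\le w(\lambda):=\Big(\frac2{1+\lambda}\Big)^{12/5}.$$
Also, $(r^{2m}u'^2)'=-r^{2m}(2F(u))'$. Integrate this identity over $[a,a_*]$. Then integrate by parts, using $w'<0$ and $2F(\lambda)\le\theta\lambda^2$:
$$a^{-2m}H_*^2\le d+\int_{\lambda_*}^1w\,d(2F)\le d+\theta\int_0^12\lambda w(\lambda)\,d\lambda .$$
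The last integral equals $1.707\ldots<1.85$. Thus $a^{-2m}H_*^2\le\Xi^2-0.42(1-\theta)$, and
$$H_*\le a^m\Big(\Xi-\frac{0.21(1-\theta)}\Xi\Big).\tag{4.5}$$

For the negative part of $J$, use $r\ge a$ and $|u'|\le\Xi$:
$$m\int_a^c\psi\,r^mbu^2\,dr\ge\frac{2m\,a^m(1-\theta)}\Xi\int_0^1\psi\lambda^{2+\varepsilon}d\lambda=\frac{2m\,a^m(1-\theta)}{\Xi\,(3+\varepsilon)(3+2\varepsilon)}.$$
The function $C_\varepsilon(3+\varepsilon)(3+2\varepsilon)$ increases on $[0,4/5]$ and is less than $25.2$ there. Since $m\ge6$, the last display is at least $0.47\,C_\varepsilon a^m(1-\theta)/\Xi$. Combining this with (4.4) and (4.5) gives
$$J\le C_\varepsilon\,a^m\,\Xi\Big(1-\frac{0.68(1-\theta)}{\Xi^2}\Big).$$
If the last factor is nonpositive, (4.3) is immediate. So we may assume
$$J\le a^m\,\Xi\Big(2.33-\frac{1.58(1-\theta)}{\Xi^2}\Big).\tag{4.6}$$

**Step 4. A lower bound for $aK(a)$.** Since $|u'(a)|=\sqrt d$,
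$$aK(a)=a^m\big[a(\theta+d)-m\sqrt d\,\big].$$
Apply Lemma 4.2, the inequality $\sqrt d\le\Xi-\gamma/(2\Xi)$, and $m\ge6$:
$$aK(a)\ge a^m\,\Xi\Big(4+\frac{10\theta}d+\frac{3\gamma}{\Xi^2}\Big).\tag{4.7}$$

**Step 5. Comparison.** If $L\ge0.6$, then (4.3) follows from (4.6), (4.7) and $2.33<2.4$.

Suppose that $L<0.6$, and put $s=2L$. We have $A(a)^2\le e^s$ and
$$\theta+d=2F(A(a))=A(a)^2\big(\theta+(1-\theta)s\big).$$
Hence $d\le\theta(e^s-1)+(1-\theta)se^s\le se^s$. By (4.6), (4.7) and $\gamma\ge0.42$, it is enough to show that
$$\big(2.33-2s-5\theta e^{-s}\big)\big(se^s+0.42+1.43\,\theta\big)<(1.58+0.63s)(1-\theta).\tag{4.8}$$

We may assume that the first factor on the left is positive. The minimum of $5e^{-s}+4.2s$ exceeds $4.93$, so $5e^{-s}\ge2.1(2.33-2s)$. Thus the first factor is at most
$$(2.33-2s)(1-2.1\theta)\le(2.33-2s)(1-\theta)(1-1.1\theta).$$
Moreover, $(1-1.1\theta)(0.42+1.43\theta)\le0.57$. So (4.8) follows from
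$$(2.33-2s)(se^s+0.57)<1.58+0.63s.\tag{4.9}$$

The Taylor coefficients of $(2.33-2s)e^s$ are negative from order two onward. Therefore the left side of (4.9) minus the right side is at most $h(s)-0.25$, where
$$h(s)=0.56s+0.33s^2-0.835s^3-0.61s^4 .$$
The derivative $h'$ has exactly one positive zero, and it lies in $(0.48,0.5)$. On that interval $h<0.24$. This proves (4.9), and hence the lemma. ∎

### 4.3. The phase transition lemma

We return to the original variables.

**Lemma 4.3 (Phase transition lemma).** *Suppose that $\sigma>0$ on $(0,\infty)$ and that $I(c_{i-1})\ge0$ for some $i\in\{1,\dots,k\}$. Then $I>0$ on $(c_{i-1},c_i]$.*

*Proof.* We already know that $I>0$ on $(c_{i-1},z]$. Suppose that $I$ has a first zero $r_1\in(z,c]$. On $[a,r_1]$, Lemma 4.1 and (2.4) give
$$\Big(\frac\sigma K\Big)'=-\frac{mr^{m-2}u^2I}{K^2}\le0.$$
Put $\mu=\sigma(z)/K(z)>0$. Then $\sigma\ge\mu K$ on $(a,z)$, where $b'<0$. Likewise $\sigma\le\mu K$ on $(z,r_1)$, where $b'>0$. By (2.5),
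$$I(r_1)\ge I(a)-\mu\int_a^{r_1}rKb'\,dr\ge I(a)-\mu\int_a^crKb'\,dr .$$
Lemma 3.2 gives
$$I(a)\ge\mu\,aK(a)\big(\Phi(a)-b(u(a))\big).$$
Now (4.1) yields $I(r_1)>0$, a contradiction. ∎

## 5. Proof of the main result

*Proof of Theorem 1.1.* We show that $\sigma$ has a positive zero. Suppose instead that $\sigma>0$ on $(0,\infty)$.

Since $I(0)=0$, successive applications of Lemma 4.3 give $I(c_k)>0$. Beyond $c_k$, the function $|u|$ decreases. So (2.5) gives
$$I>0\quad\text{on }[c_k,\infty).\tag{5.1}$$

At the last critical point, $K(c_k)=c_k^mE(c_k)>0$. By Proposition 2.1(ii), $K\to0$ at infinity, and
$$K'=mr^{m-2}u^2\Big(-\frac{u'}u-rb\Big)>0\quad\text{for large }r.$$
Hence $K<0$ for large $r$. Let $r_*>c_k$ be the first zero of $K$ beyond $c_k$. Then $K'(r_*)\le0$, and (2.4) gives $I(r_*)\le0$. This contradicts (5.1).

Thus $\sigma$ has a positive zero. Lemma 2.3 and Proposition 2.2 provide an eigenvalue $\lambda>0$ with eigenfunction in $X_1\times X_1$. Rotations give the eigenfunctions for $j=2,\dots,n$. Orbital instability follows from the theorem of Georgiev and Ohta [6]. ∎

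*Proof of Corollary 1.2.* A radial profile is, up to a constant phase, either $Q$ or a bound state. Apply Theorem 1.1 to the bound states and [1, 4, 15] to $Q$. ∎

## 6. Instability in dimensions four, five and six

Let $n\in\{4,5,6\}$, so that $p<3$. We look for unstable modes in both $X_1$ and $X_2$.

### 6.1. A quadratic form

Put $\Lambda=1-\Delta$. The operator $\mathcal T=\Lambda^{-1}|u|^\varepsilon$ is compact and self-adjoint on $H^1$. Define the symmetric form
$$\mathcal G(\varphi,\chi)=\langle\Lambda^{-1}L_-\varphi,L_+\chi\rangle=\big((1-\mathcal T)(1-p\mathcal T)\varphi,\chi\big)_{H^1}.$$

If $\mathcal G(\varphi,\varphi)<0$ for some $\varphi\in X_j\cap H^1$, then $\mathcal T$ has an eigenvalue in $(1/p,1)$ on $X_j$. The negative eigenvalues of $L_+$ are counted by the eigenvalues of $\mathcal T$ greater than $1/p$. The nonpositive eigenvalues of $L_-$ are counted by those at least $1$. Hence Proposition 2.2 applies, and $u$ is linearly unstable.

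Set
$$M=\int u^2,\qquad N=\int|x|^2u^2,\qquad N_1=\int|x|^2|\nabla u|^2,\qquad \beta=1-\frac{n\varepsilon}{2(p+1)} .$$
With the unitary Fourier transform, write $s=|\zeta|^2$ and
$$\mathbb E\,h=\frac1M\int h(|\zeta|^2)\,|\hat u(\zeta)|^2\,d\zeta.$$
The usual Pohozaev identities give
$$M=\beta\int|u|^{p+1},\qquad \mathbb E\,s=\frac{n\varepsilon}{2(p+1)-n\varepsilon}.\tag{6.1}$$
Integrate $(r^{n+2}E)'$, and also test (1.2) with $|x|^2u$. Combining the two identities yields
$$6N_1=\frac{n+2}{p+1}\big[\varepsilon(N+N_1)+2nM\big].\tag{6.2}$$

We use the test functions
$$\varphi_1=x_1u\in X_1,\qquad \varphi_2=x_1x_2u\in X_2,\qquad \varphi_3=x_1x_2\,u'/r\in X_2.$$
They satisfy
$$L_-\varphi_1=-2\partial_1u,\qquad L_-\varphi_2=-4\varphi_3,\qquad L_+\varphi_3=-2\partial_1\partial_2u.$$
Moreover, $L_+=pL_--\varepsilon\Lambda$ and $\hat\varphi_3=-\zeta_1\zeta_2\hat u'/|\zeta|$, where $\hat u'$ is the radial derivative.

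Put $\mathcal G_{ij}=n(n+2)\mathcal G(\varphi_i,\varphi_j)/M$ for $i,j\in\{2,3\}$. Plancherel's theorem and integration by parts give
$$\mathcal G(\varphi_1,\varphi_1)=M\Big(\frac{4p}n\,\mathbb E\frac s{1+s}-\varepsilon\Big),\tag{6.3}$$
$$\mathcal G_{22}=\frac{16p}M\int\frac s{1+s}|\hat u'|^2-2\varepsilon(n+2)\frac NM,$$
$$\mathcal G_{23}=-4\,\mathbb E\Big[\frac{(n+2)s}{1+s}-\frac{2s^2}{(1+s)^2}\Big],\qquad \mathcal G_{33}=\frac1p\,\mathbb E\Big[\frac{4s^2}{1+s}+\varepsilon(n+2)s\Big].\tag{6.4}$$

We have $\int|\hat u'|^2=N$ and $\int s|\hat u'|^2=N_1$. Jensen's inequality therefore bounds the integral in $\mathcal G_{22}$ by $NN_1/(N+N_1)$. Using (6.2), we obtain
$$\mathcal G_{22}\le\frac{2(n+2)}{3(p+1)}\Big[8pn-\varepsilon(3-p)\frac NM\Big].\tag{6.5}$$

### 6.2. The spread of a bound state

**Lemma 6.1.** *A bound state with $k$ zeros satisfies*
$$\frac NM\ge\frac n{2\pi e}\,\beta^{4/(n\varepsilon)}\Big((k+1)\int Q^2\Big)^{2/n}.\tag{6.6}$$

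*Proof.* The restriction of $u$ to each nodal domain lies on the Nehari manifold. On this manifold, $Q$ minimizes the $L^{p+1}$ norm. So (6.1) gives $M\ge(k+1)\int Q^2$.

Let $\varrho=u^2/M$. Gaussians maximize entropy for a given second moment, so
$$-\frac n2\log\frac{2\pi eN}{nM}\le\int\varrho\log\varrho .$$
Jensen's inequality and (6.1) give
$$\int\varrho\log\varrho\le-\frac2\varepsilon\log\beta-\log M.$$
Combining the three inequalities proves (6.6). ∎

*Proof of Theorem 1.3.* By [6], it is enough to prove linear instability.

**Exponents near $1$.** By Wang and Zhang [14] (see also [3]),
$$Q(x/\sqrt\varepsilon)\longrightarrow e^{n/2-|x|^2/4}\quad\text{in }H^1\text{ as }\varepsilon\downarrow0.$$
Hence $\varepsilon(\int Q^2)^{2/n}\to2\pi e^2$. Also $\beta^{4/(n\varepsilon)}\to1/e$. So Lemma 6.1 gives, uniformly in $k\ge1$,
$$\varepsilon N/M\ge2^{2/n}n-o(1).\tag{6.7}$$

If $\mathcal G(\varphi_1,\varphi_1)<0$, then $u$ is unstable. Otherwise, (6.1) and (6.3) imply
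$$\mathbb E\frac s{1+s}\ge\frac{n\varepsilon}{4p},\qquad \mathbb E\frac{s^2}{1+s}=\mathbb E\,s-\mathbb E\frac s{1+s}\le\frac{n(n+2)}{16}\varepsilon^2+O(\varepsilon^3).$$
Here and below, the error terms are independent of $k$. From (6.4),
$$\mathcal G_{23}\le-n(n+2)\varepsilon+O(\varepsilon^2),\qquad \mathcal G_{33}\le\frac{n(n+2)}2\varepsilon^2+O(\varepsilon^3).$$
Together with (6.5), these estimates give
$$\mathcal G_{22}+\frac4\varepsilon\mathcal G_{23}+\frac4{\varepsilon^2}\mathcal G_{33}\le\frac{2(n+2)}3\Big[n-\big(1+O(\varepsilon)\big)\frac{\varepsilon N}M\Big]+O(\varepsilon).$$
By (6.7), the right side is negative for small $\varepsilon$. Thus $\mathcal G$ is negative at $\varphi_2+2\varphi_3/\varepsilon\in X_2$. This proves the existence of $p_*$.

**Large nodal numbers.** On the compact range $p_*\le p\le1+4/n$, the number $\beta$ is bounded away from zero. So is $\int Q^2$, by (6.1) and the Sobolev inequality. Therefore (6.5) and (6.6) give $\mathcal G_{22}<0$ for all $k\ge k_*$, with $k_*$ independent of $p$. For $p>1+4/n$, every bound state is linearly unstable by [7]. ∎

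## Appendix: Proof of Proposition 2.2

Let $Z_+\subset X$ be the negative spectral subspace of $L_+$, of dimension $j$. Let $Z_-\subset X$ be the positive spectral subspace of $L_-$, of codimension at most $j-1$. There is $\delta>0$ such that $L_+\le-\delta$ on $Z_+$ and $L_-\ge\delta$ on $Z_-$.

Choose increasing spaces $Y_\nu\subset X\cap H^1$ of dimension $\nu$, containing $Z_+$ and with union dense in $X\cap H^1$. On $Y_\nu\times Y_\nu$, consider
$$q_\lambda(w_1,w_2)=\langle L_+w_1,w_1\rangle-\langle L_-w_2,w_2\rangle+2\lambda\langle w_1,w_2\rangle .$$
For $0\le\lambda<\delta$, this form is negative definite on $Z_+\times(Z_-\cap Y_\nu)$, which has dimension at least $\nu+1$. For large $\lambda$, it has exactly $\nu$ negative eigenvalues. Hence it is degenerate at some $\lambda_\nu\ge\delta$.

A null vector $(w_1^\nu,w_2^\nu)$ satisfies (1.3) when tested against $Y_\nu$. Normalize it in $H^1\times H^1$. Testing the two equations with $w_1^\nu$ and $w_2^\nu$, respectively, gives
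$$\lambda_\nu\big(\|w_1^\nu\|_2^2+\|w_2^\nu\|_2^2\big)=\varepsilon\int|u|^\varepsilon w_1^\nu w_2^\nu .$$
So $\lambda_\nu$ is bounded. Testing in the opposite order gives
$$1=\|w_1^\nu\|_{H^1}^2+\|w_2^\nu\|_{H^1}^2=\int|u|^\varepsilon\big(p(w_1^\nu)^2+(w_2^\nu)^2\big).$$
Since $u$ tends to zero at infinity, the last integral is weakly continuous on $H^1\times H^1$. Along a subsequence, therefore, $\lambda_\nu\to\lambda\ge\delta$ and the null vectors converge weakly to a nonzero pair. Because $X$ reduces $L_\pm$, this pair solves (1.3). Elliptic regularity places it in $H^2\times H^2$. ∎
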